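\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\calE}{\mathcal E}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{On Hadwiger's covering conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hadwiger's conjecture predicts that every $n$-dimensional convex body can be covered by $2^n$ translates of its interior. For bodies without a center of symmetry, the classical upper bound passes through the Rogers--Shephard inequality and grows like $4^n$. We prove that $2^n(n\log n+n\log\log n+5n)$ translates suffice for every convex body, which determines the exponential growth rate in Hadwiger's problem. We also prove the fractional form of the conjecture, due to Nasz\'odi, including its equality cases. Both results follow from a covering estimate in which the Minkowski sum takes the place of the difference body. Finally, we relate this estimate to Schneider's higher-order difference bodies.
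\end{abstract}

\maketitle

\section{Introduction}

Let $K\subset\RR^n$ be a convex body with non-empty interior and let $DK=K-K$ be its difference body. The inequality of Rogers and Shephard \cite{RS57} states that
\begin{align}
\label{eq:RS}
\vol_n(DK)\leq\binom{2n}{n}\vol_n(K).
\end{align}
Godbersen conjectured a term-wise version of \eqref{eq:RS} for mixed volumes, and Schneider \cite{Schneider70} extended \eqref{eq:RS} to difference bodies of higher order. Kotrbat\'y \cite{K25} studied a common refinement of the two statements and proved it for anti-blocking bodies. The general case was then established by Kotrbat\'y and Mouamine \cite{KM26}, and the equality cases were settled in \cite{FPS26,FKMW26}. All these inequalities are attained by simplices, so none of them can be improved.

One of the main uses of \eqref{eq:RS} is in the theory of coverings. For sets $A,T\subset\RR^n$, let $N(A,T)$ be the least number of translates of $T$ whose union contains $A$. The number $N(K,\interior K)$ is also the least number of smaller positive homothets of $K$ that cover $K$, and the least number of directions that illuminate its boundary. The following conjecture goes back to Levi \cite{Levi55} and Hadwiger \cite{Hadwiger57}, and in these other forms to Gohberg--Markus and to Boltyanski, see the survey \cite{BezdekKhan18}.

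\begin{conjecture}[Hadwiger]
\label{conj:Hadwiger}
Every convex body $K\subset\RR^n$ satisfies $N(K,\interior K)\leq 2^n$, with equality only if $K$ is a parallelotope.
\end{conjecture}

Levi proved the planar case, and the conjecture is open for every $n\geq3$. The classical general bound combines Rogers' estimate \cite{Rogers57} for the density of coverings of space with a volume argument, see \cite{RogersZong97}. It reads
\begin{align}
\label{eq:Rogers}
N(K,\interior K)\leq\frac{\vol_n(DK)}{\vol_n(K)}\,(n\log n+n\log\log n+5n).
\end{align}
The volume ratio equals $2^n$ if $K$ is centrally symmetric. In general one only has \eqref{eq:RS}, which gives $4^{n+o(n)}$. Huang, Slomka, Tkocz, and Vritsiou \cite{HSTV22} improved this to $4^ne^{-c\sqrt n}$. The work of Campos, van Hintum, Morris, and Tiba \cite{CHMT24}, together with the solution of the slicing problem by Klartag and Lehec \cite{KL25}, gives $4^ne^{-cn}$ for a small absolute constant $c>0$. This is the best general bound in the literature known to us. These improvements estimate $N(K,\interior K)$ in terms of $2^n\vol_n(K)/\vol_n(K\cap-K)$. That quantity is at least $e^{n-o(n)}$ for a simplex \cite{FaryRedei50}, so the method cannot reach the conjectured growth rate.

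The same gap between symmetric and general bodies appears in the linear relaxation of the problem. Nasz\'odi \cite{Naszodi09} introduced the fractional illumination number $i^*(K)$, in which a finite set of directions is replaced by a measure on the sphere, see Section \ref{s:background}. He showed that $i^*(K)\leq\vol_n(DK)/\vol_n(K)$ and proposed the following weak form of Conjecture \ref{conj:Hadwiger}.

\begin{conjecture}[Nasz\'odi]
\label{conj:Naszodi}
Every convex body $K\subset\RR^n$ satisfies $i^*(K)\leq2^n$, with equality only if $K$ is a parallelotope.
\end{conjecture}

For symmetric bodies, the inequality follows from Nasz\'odi's bound, and the equality cases were found by Artstein-Avidan and Slomka \cite{AS15}.

Our main result removes the symmetry assumption from the bound of order $2^n$.

\begin{theorem}
\label{thm:main}
Let $n\geq3$. Every convex body $K\subset\RR^n$ satisfies
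\begin{align}
\label{eq:main}
N(K,\interior K)\leq2^n\,(n\log n+n\log\log n+5n).
\end{align}
\end{theorem}

Thus Conjecture \ref{conj:Hadwiger} holds up to a factor $(1+o(1))\,n\log n$, and the largest value of $N(K,\interior K)$ in dimension $n$ is $2^{n+O(\log n)}$. We do not remove this factor, and Conjecture \ref{conj:Hadwiger} itself remains open. The fractional problem, on the other hand, is solved completely. Let $N^*(A,T)$ denote the fractional covering number, defined in Section \ref{s:background}.

\begin{theorem}
\label{thm:fractional}
For every non-empty compact set $A\subset\RR^n$ and every convex body $L\subset\RR^n$,
\begin{align}
\label{eq:fractional}
N^*(A,\interior L)\leq\frac{\vol_n(A+L)}{\vol_n(L)}.
\end{align}
In particular, $N^*(K,\interior K)\leq2^n$ for every convex body $K$. Equality holds in the last inequality if and only if $K$ is a parallelotope. Consequently, Conjecture \ref{conj:Naszodi} is true.
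\end{theorem}

The point of \eqref{eq:fractional} is the sign. A translate $L+x$ meets $A$ exactly when $x\in A-L$, and the usual estimate, obtained by giving all these translates the same weight, has $\vol_n(A-L)$ in the numerator. The same change of sign is possible for ordinary coverings.

\begin{theorem}
\label{thm:pairs}
Let $n\geq3$. For every non-empty compact set $A\subset\RR^n$ and every convex body $L\subset\RR^n$,
\begin{align*}
N(A,\interior L)\leq\frac{\vol_n(A+L)}{\vol_n(L)}\,(n\log n+n\log\log n+7n).
\end{align*}
\end{theorem}

The strict inequality in Theorem \ref{thm:fractional} also yields two statements with the exact constant of Hadwiger's conjecture. Let $N_k(A,T)$ be the least number of translates of $T$, with repetitions allowed, that cover every point of $A$ at least $k$ times, and let $K^p=K\times\dots\times K\subset\RR^{pn}$.

\begin{corollary}
\label{cor:exact}
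Let $K\subset\RR^n$ be a convex body that is not a parallelotope.
\begin{enumerate}
\item[(a)] $N_k(K,\interior K)<k\,2^n$ for all sufficiently large $k$.
\item[(b)] $N(K^p,\interior K^p)<2^{pn}$ for all sufficiently large $p$. That is, Conjecture \ref{conj:Hadwiger} holds for all high Cartesian powers of every convex body.
\end{enumerate}
\end{corollary}

The proof of Theorem \ref{thm:fractional} is short. The sets $y-L$, $y\in A$, which describe the covering problem, have the same pairwise intersection volumes as the sets $y+L$. The latter lie in $A+L$, so they must overlap substantially. This is the continuous, weighted form of a standard fact of additive combinatorics, namely that additive energy does not change when one of the two sets is reflected, see Tao and Vu \cite[Section 2.3]{TaoVu06}. The use of the translates $y+K\subset2K$ goes back to Danzer and Gr\"unbaum \cite{DG62}, whose theorem we also need for the equality cases. We turn the overlap into a fractional covering by minimizing a quadratic form over probability measures, as in the Motzkin--Straus proof of Tur\'an's theorem \cite{MS65}. The passage from fractional to ordinary coverings is the greedy method of Lov\'asz \cite{Lovasz75} applied to a net, compare \cite{AS15,Naszodi16}.

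In the last section we show that the same argument gives a sharp lower bound for averages of the higher-order covariogram, whose support is Schneider's higher-order difference body.

\section{Background}
\label{s:background}

\subsection{Covering and illumination}

Throughout, $n\geq2$, a convex body is a compact convex set with non-empty interior, $\log$ is the natural logarithm, and $|P|$ is the cardinality of a finite set $P$. All measures are finite Borel measures.

Let $T\subset\RR^n$ be open. A point $y$ lies in $T+x$ if and only if $x\in y-T$. Accordingly, a measure $\mu$ on $\RR^n$ is called a \emph{fractional covering} of $A$ by $T$ if
$$
\mu(y-T)\geq1\quad\text{for all }y\in A.
$$
The fractional covering number $N^*(A,T)$ is the infimum of $\mu(\RR^n)$ over all such measures. Ordinary coverings correspond to sums of Dirac measures.

A direction $u\in S^{n-1}$ illuminates a point $y\in\partial K$ if $y+su\in\interior K$ for some $s>0$. The number $i^*(K)$ is the infimum of $\nu(S^{n-1})$ over all measures $\nu$ on $S^{n-1}$ such that, for every $y\in\partial K$, the set of directions illuminating $y$ has measure at least $1$.

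We will use the following consequence of Fatou's lemma. For a measure $\mu$ on $\RR^n$, the function $x\mapsto\mu(x-C)$ is lower semicontinuous if $C$ is open, and upper semicontinuous if $C$ is compact.

\subsection{Covariogram}

The normalized covariogram of a convex body $L$ is
$$
c_L(z)=\frac{\vol_n\big(L\cap(L+z)\big)}{\vol_n(L)},\qquad z\in\RR^n.
$$
It is continuous and even. For $y,y'\in\RR^n$, the set $(y-L)\cap(y'-L)$ is the image of $(y+L)\cap(y'+L)$ under the reflection $x\mapsto y+y'-x$. Hence
\begin{align}
\label{eq:cov}
\vol_n\big((y-L)\cap(y'-L)\big)=\vol_n\big((y+L)\cap(y'+L)\big)=\vol_n(L)\,c_L(y-y').
\end{align}

We also recall an observation of Stein \cite{Stein56}. The function $z\mapsto\vol_n(L\cap(z-L))$ is supported in $2L$ and has integral $\vol_n(L)^2$, so it attains a value of at least $2^{-n}\vol_n(L)$. After a translation of $L$ we may therefore assume that
\begin{align}
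\label{eq:Stein}
\vol_n(L\cap-L)\geq2^{-n}\vol_n(L).
\end{align}
In this position $0\in\interior L$.

\subsection{Antipodal sets}

Two points $v,w$ of a convex body $K$ are antipodal if they lie in two distinct parallel supporting hyperplanes of $K$. Equivalently, $v-w\notin\interior DK$.

\begin{theorem}[Danzer--Gr\"unbaum \cite{DG62}]
\label{thm:DG}
An $n$-dimensional polytope whose vertices are pairwise antipodal has at most $2^n$ vertices. If it has exactly $2^n$ vertices, then it is a parallelotope.
\end{theorem}

\section{Genealogy of the estimates}
\label{s:genealogy}

In this section we deduce all the results stated in the introduction from the assertions of Theorem \ref{thm:fractional} about $N^*$. Those assertions are proved, independently of this section, in Section \ref{s:proof}.

\begin{proposition}
\label{pro:illumination}
Every convex body $K$ satisfies $i^*(K)\leq N^*(K,\interior K)$. If $K$ is a parallelotope, then both numbers are at least $2^n$.
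\end{proposition}

\begin{proof}
Let $\mu$ be a fractional covering of $K$ by $\interior K$. If $y\in\partial K$ and $x\in y-\interior K$, then $x\neq0$ and $y-x\in\interior K$, so $-x/\|x\|$ illuminates $y$. The image of $\mu|_{\RR^n\setminus\{0\}}$ under $x\mapsto-x/\|x\|$ is thus admissible in the definition of $i^*(K)$. This proves the first claim. The second follows because no direction illuminates two vertices of a parallelotope.
\end{proof}

In particular, the assertions about $N^*$ imply Conjecture \ref{conj:Naszodi}. For ordinary coverings we need two standard lemmas.

\begin{lemma}
\label{lem:net}
Let $A$ be non-empty and compact, let $L$ satisfy \eqref{eq:Stein}, and let $\delta>0$. There is a finite set $P\subset A$ such that $A\subset P+\delta L$ and
$$
|P|\leq2^n\,\frac{\vol_n(A+\frac\delta2L)}{\vol_n(\frac\delta2L)}.
$$
\end{lemma}

\begin{proof}
Put $L_0=L\cap-L$. If $P\subset A$ is such that the sets $q+\frac\delta2L_0$, $q\in P$, are pairwise disjoint, then the bound on $|P|$ follows from \eqref{eq:Stein}, because these sets lie in $A+\frac\delta2L$. Take such a set $P$ of maximal cardinality. For each $y\in A$, the set $y+\frac\delta2L_0$ meets some $q+\frac\delta2L_0$ with $q\in P$. Hence $y\in q+\delta L_0\subset q+\delta L$.
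\end{proof}

\begin{lemma}
\label{lem:greedy}
Let $P$ be a non-empty finite set and let $T$ be open. If $N^*(P,T)\leq t$ and $|P|\leq Rt$ for some $R\geq1$, then
$$
N(P,T)\leq t(1+\log R)+1.
$$
\end{lemma}

\begin{proof}
Let $Q\subset P$ and let $\mu$ be a fractional covering of $P$ by $T$. Then
$$
\int|Q\cap(T+x)|\,d\mu(x)=\sum_{y\in Q}\mu(y-T)\geq|Q|.
$$
Since $\mu(\RR^n)$ can be taken arbitrarily close to $N^*(P,T)$, some translate of $T$ contains at least $|Q|/t$ points of $Q$. Apply this repeatedly to the set of points not yet covered. After $j=\lceil t\log R\rceil$ steps, at most $|P|e^{-j/t}\leq t$ points remain. We cover them one at a time.
\end{proof}

The lemmas are combined as follows. If $\lambda,\delta>0$ and $\lambda+\delta=1$, then $\interior\lambda L+\delta L\subset\interior L$. Therefore
\begin{align}
\label{eq:transfer}
A\subset P+\delta L\quad\Longrightarrow\quad N(A,\interior L)\leq N(P,\interior\lambda L).
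\end{align}

\begin{proposition}
\label{pro:rounding}
Inequality \eqref{eq:fractional} implies that, for all $0<\varepsilon\leq1$, all convex bodies $K,L$, and all non-empty compact sets $A$,
\begin{align}
\label{eq:epsK}
N(K,\interior K)&\leq2^n(1+\varepsilon)^n\Big(1+n\log\Big(3+\frac1\varepsilon\Big)\Big)+1,\\
\label{eq:epsAL}
N(A,\interior L)&\leq\frac{\vol_n(A+L)}{\vol_n(L)}\,(1+\varepsilon)^n\Big(1+n\log\frac4\varepsilon\Big)+1.
\end{align}
\end{proposition}

\begin{proof}
Translate $L$ so that \eqref{eq:Stein} holds. Let $0<\lambda<1$ and $\delta=1-\lambda$, and take $P\subset A$ from Lemma \ref{lem:net}. By \eqref{eq:fractional},
$$
N^*(P,\interior\lambda L)\leq t:=\frac{\vol_n(A+\lambda L)}{\vol_n(\lambda L)}.
$$

For \eqref{eq:epsK}, let $A=L=K$ and $\lambda=1/(1+2\varepsilon)$. Then $t=(1+1/\lambda)^n=2^n(1+\varepsilon)^n$ and
$$
|P|\leq2^n\Big(1+\frac2\delta\Big)^n=2^n\Big(3+\frac1\varepsilon\Big)^n\leq\Big(3+\frac1\varepsilon\Big)^nt.
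$$

For \eqref{eq:epsAL}, let $\lambda=1/(1+\varepsilon)$, so that $\delta=\varepsilon\lambda$. Since $0\in L$ and $\delta/2\leq\lambda\leq1$, we have
$$
t\leq(1+\varepsilon)^n\,\frac{\vol_n(A+L)}{\vol_n(L)}\qquad\text{and}\qquad|P|\leq2^n\Big(\frac{2\lambda}\delta\Big)^nt=\Big(\frac4\varepsilon\Big)^nt.
$$

In both cases the claim follows from Lemma \ref{lem:greedy} and \eqref{eq:transfer}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:pairs}]
Put $\ell=\log n>1$, $s=1/\ell$, and $\varepsilon=1/(n\ell)$. Then $(1+\varepsilon)^n\leq e^s\leq1+(e-1)s$. As $0<s\log\ell\leq1/e$, this gives
\begin{align}
\label{eq:elementary}
e^s(\ell+\log\ell)\leq\ell+\log\ell+(e-1)\Big(1+\frac1e\Big)<\ell+\log\ell+2.36.
\end{align}

We have $n\log(3+n\ell)\leq n(\ell+\log\ell)+3s$. Thus \eqref{eq:epsK} and \eqref{eq:elementary} yield
$$
\frac{N(K,\interior K)}{2^nn}\leq\ell+\log\ell+2.36+\frac{e^s(1+3s)+2^{-n}}n.
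$$
For $n\geq4$ the last term is less than $2$, and \eqref{eq:main} follows. For $n=3$, the right-hand side of \eqref{eq:epsK} is less than $117$, while that of \eqref{eq:main} exceeds $148$. This proves Theorem \ref{thm:main}.

Similarly, \eqref{eq:epsAL}, \eqref{eq:elementary}, and $\vol_n(A+L)\geq\vol_n(L)$ yield
$$
\frac{N(A,\interior L)}n\cdot\frac{\vol_n(L)}{\vol_n(A+L)}\leq\ell+\log\ell+2.36+e^s\Big(\log4+\frac1n\Big)+\frac1n.
$$
The sum of the last two terms decreases with $n$ and is less than $4.61$ for $n=3$. This proves Theorem \ref{thm:pairs}.
\end{proof}

\begin{remark}
Inequality \eqref{eq:epsK} is already useful in small dimensions. With $\varepsilon=1/20$ it gives $N(K,\interior K)\leq682$ in $\RR^5$, and with $\varepsilon=1/25$ it gives $N(K,\interior K)\leq1701$ in $\RR^6$. The bounds of Arman, Bondarenko, and Prymak \cite{ABP25} in these dimensions are $933$ and $6137$.
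\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:exact}]
Translate $K$ so that \eqref{eq:Stein} holds. By Theorem \ref{thm:fractional}, there is a fractional covering $\mu_0$ of $K$ by $\interior K$ with $\mu_0(\RR^n)<2^n$. Choose $\theta<1$ such that $t:=\mu_0(\RR^n)/\theta<2^n$. The sets
$$
\{y\in\RR^n\mid\mu_0(y-\interior\lambda K)>\theta\},\qquad0<\lambda<1,
$$
are open, increase with $\lambda$, and together cover $K$. By compactness, one of them contains $K$. For this $\lambda$, the measure $\mu=\mu_0/\theta$ is a fractional covering of $K$ by $\interior\lambda K$ of mass $t$. By Lemma \ref{lem:net}, there is a finite set $P\subset K$ with $K\subset P+(1-\lambda)K$.

(a) Let $x_1,x_2,\dots$ be independent random vectors with law $\mu/t$, and fix $t'$ with $t<t'<2^n$. Each $q\in P$ lies in $\interior\lambda K+x_j$ with probability at least $1/t$. By the law of large numbers, almost surely the following holds for all large $M$: every $q\in P$ lies in at least $M/t'$ of the sets $\interior\lambda K+x_j$, $j\leq M$. Then every point of $K$ lies in at least $M/t'$ of the sets $\interior K+x_j$, $j\leq M$. For large $k$ we may take $M=k2^n-1$, since then $M/t'\geq k$.

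(b) The product measure $\mu^{\otimes p}$ is a fractional covering of $P^p$ by $\interior\lambda K^p$, and $K^p\subset P^p+(1-\lambda)K^p$. Since $t\geq1$, Lemma \ref{lem:greedy} applies with $R=|P|^p$. Together with \eqref{eq:transfer} it gives
$$
N(K^p,\interior K^p)\leq t^p\big(1+p\log|P|\big)+1,
$$
which is less than $2^{pn}$ for large $p$.
\end{proof}

\section{Proof of the fractional estimate}
\label{s:proof}

For a convex body $L$ and a compactly supported probability measure $\pi$ on $\RR^n$, define the energy
$$
\calE_L(\pi)=\iint c_L(y-y')\,d\pi(y)\,d\pi(y')
$$
and the two functions
$$
f(x)=\pi(x+L)=\int\mathbf 1_{y-L}(x)\,d\pi(y),\qquad g(x)=\pi(x-L)=\int\mathbf 1_{y+L}(x)\,d\pi(y).
$$
By Fubini's theorem and \eqref{eq:cov},
\begin{align}
\label{eq:moments}
\int f=\int g=\vol_n(L)\qquad\text{and}\qquad\int f^2=\int g^2=\vol_n(L)\,\calE_L(\pi).
\end{align}
The function $g$ will be used to bound the energy, and $f$ to construct the covering.

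\begin{lemma}
\label{lem:energy}
If $\pi$ is supported in a compact set $A$, then
$$
\calE_L(\pi)\geq\frac{\vol_n(L)}{\vol_n(A+L)}.
$$
Equality holds if and only if $g$ is constant almost everywhere on $A+L$.
\end{lemma}

\begin{proof}
The function $g$ vanishes outside $A+L$. By the Cauchy--Schwarz inequality and \eqref{eq:moments},
$$
\vol_n(L)^2=\Big(\int_{A+L}g\Big)^2\leq\vol_n(A+L)\int g^2=\vol_n(A+L)\vol_n(L)\,\calE_L(\pi).
$$
The equality condition is that of the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}
\label{lem:equality}
Let $\pi$ be a probability measure on a convex body $K$. Then $\calE_K(\pi)=2^{-n}$ if and only if $K$ is a parallelotope and $\pi$ is the uniform measure on its vertices.
\end{lemma}

\begin{proof}
We use Lemma \ref{lem:energy} with $A=L=K$, so that $A+L=2K$. If $K$ is a parallelotope, the translates of $K$ by its vertices tile $2K$. This gives one implication.

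Assume conversely that $\calE_K(\pi)=2^{-n}$. Then $g=2^{-n}\mathbf 1_{2K}$ almost everywhere. Since $g$ is upper semicontinuous and $2K$ is the closure of its interior,
\begin{align}
\label{eq:lower}
\pi(x-K)\geq2^{-n}\quad\text{for all }x\in2K.
\end{align}
The function $x\mapsto\pi(x-\interior K)$ is lower semicontinuous and does not exceed $g$. The set where it is larger than $2^{-n}$ is therefore open and of measure zero, hence empty. Thus
\begin{align}
\label{eq:upper}
\pi(x-\interior K)\leq2^{-n}\quad\text{for all }x\in\RR^n.
\end{align}

Let $v$ be an extreme point of $K$. Then $K\cap(2v-K)=\{v\}$, so \eqref{eq:lower} with $x=2v$ gives $\pi(\{v\})\geq2^{-n}$. The reverse inequality follows from \eqref{eq:upper} with any $x\in v+\interior K$. Consequently, $K$ has finitely many extreme points. So it is a polytope, and each of its vertices has mass exactly $2^{-n}$.

We claim that
\begin{align}
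\label{eq:antipodal}
y-v\notin\interior DK\quad\text{for every vertex $v$ and every }y\in\supp\pi\setminus\{v\}.
\end{align}
Otherwise, since $\interior DK=\interior K-\interior K$, there is a point $x$ such that both $x-v$ and $x-y$ belong to $\interior K$. The open set $x-\interior K$ then contains $v$ as well as a neighborhood of $y$ that misses $v$. This neighborhood has positive measure, so $\pi(x-\interior K)>2^{-n}$, contrary to \eqref{eq:upper}.

Suppose now that some $y\in\supp\pi$ is not a vertex. Let $F$ be the face of $K$, possibly $K$ itself, that contains $y$ in its relative interior, and let $v$ be a vertex of $F$. For small $\eta>0$ we have $y+\eta(y-v)\in F$, and hence $(1+\eta)(y-v)\in DK$. As $0\in\interior DK$, it follows that $y-v\in\interior DK$, contrary to \eqref{eq:antipodal}.

Hence $\pi$ is supported on the vertices. There are exactly $2^n$ of them, and they are pairwise antipodal by \eqref{eq:antipodal}. By Theorem \ref{thm:DG}, $K$ is a parallelotope.
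\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fractional}]
The probability measures on $A$ form a weakly compact set, on which $\calE_L$ is continuous because $c_L$ is. Let $\pi$ be a minimizer and put $E=\calE_L(\pi)$. By Lemma \ref{lem:energy}, $E>0$.

For $y\in A$, let $\delta_y$ be the Dirac measure at $y$ and put $U(y)=\int c_L(y-y')\,d\pi(y')$. For $0\leq s\leq1$,
$$
E\leq\calE_L\big((1-s)\pi+s\delta_y\big)=(1-s)^2E+2s(1-s)U(y)+s^2.
$$
Subtracting $E$, dividing by $s$, and letting $s\to0$, we obtain
\begin{align}
\label{eq:potential}
U(y)\geq E\quad\text{for all }y\in A.
\end{align}

Let $\mu$ be the measure on $\RR^n$ with density $f/(E\vol_n(L))$, where $f(x)=\pi(x+L)$ as above. The boundary of $L$ has Lebesgue measure zero. Hence, by \eqref{eq:cov} and \eqref{eq:potential}, every $y\in A$ satisfies
$$
\mu(y-\interior L)=\frac1{E\vol_n(L)}\int\vol_n\big((y-L)\cap(y'-L)\big)\,d\pi(y')=\frac{U(y)}E\geq1.
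$$
So $\mu$ is a fractional covering of $A$ by $\interior L$. By \eqref{eq:moments} its total mass is $1/E$, and Lemma \ref{lem:energy} gives
\begin{align}
\label{eq:final}
N^*(A,\interior L)\leq\frac1E\leq\frac{\vol_n(A+L)}{\vol_n(L)}.
\end{align}
This proves \eqref{eq:fractional}.

For $A=L=K$, the right-hand side of \eqref{eq:final} is $2^n$. If $N^*(K,\interior K)=2^n$, then $E=2^{-n}$, and $K$ is a parallelotope by Lemma \ref{lem:equality}. The converse and Conjecture \ref{conj:Naszodi} follow from Proposition \ref{pro:illumination}.
\end{proof}

\section{Relation to higher-order difference bodies}
\label{s:higher}

For $p\in\NN$, Schneider's difference body of order $p$ is
$$
D_pK=\{(x_1,\dots,x_p)\in(\RR^n)^p\mid K\cap(K+x_1)\cap\dots\cap(K+x_p)\neq\emptyset\}.
$$
It is the support of the higher-order covariogram
$$
c_{K,p}(x_1,\dots,x_p)=\frac{\vol_n\big(K\cap(K+x_1)\cap\dots\cap(K+x_p)\big)}{\vol_n(K)}.
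$$
These bodies describe which finite sets can be covered by one translate of $K$. Indeed, the points $y_0,\dots,y_p$ lie in a common translate of $K$ if and only if $(y_0-y_1,\dots,y_0-y_p)\in D_pK$. For $p\geq2$ this condition in general changes when $K$ is replaced by $-K$. Nevertheless, the symmetry \eqref{eq:cov}, which belongs to the case $p=1$, yields a sharp inequality in every order.

\begin{proposition}
\label{pro:higher}
Let $\pi$ be a probability measure on a convex body $K\subset\RR^n$ and let $p\in\NN$. Then
\begin{align}
\label{eq:higher}
\int c_{K,p}(y_0-y_1,\dots,y_0-y_p)\,d\pi(y_0)\cdots d\pi(y_p)\geq2^{-pn}.
\end{align}
Equality holds if and only if $K$ is a parallelotope and $\pi$ is the uniform measure on its vertices.
\end{proposition}

\begin{proof}
Let $f(x)=\pi(x+K)$. The substitution $x\mapsto y_0-x$ shows that
$$
\vol_n\Big(\bigcap_{i=0}^p(y_i-K)\Big)=\vol_n(K)\,c_{K,p}(y_0-y_1,\dots,y_0-y_p).
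$$
So the left-hand side of \eqref{eq:higher} equals $\int f^{p+1}/\vol_n(K)$. By \eqref{eq:moments}, $f/\vol_n(K)$ is a probability density. Jensen's inequality and Lemma \ref{lem:energy} give
$$
\int f^p\,\frac f{\vol_n(K)}\geq\Big(\int f\,\frac f{\vol_n(K)}\Big)^p=\calE_K(\pi)^p\geq2^{-pn}.
$$
If equality holds, then $\calE_K(\pi)=2^{-n}$ and Lemma \ref{lem:equality} applies. Conversely, for the uniform measure on the vertices of a parallelotope, $f$ takes only the values $0$ and $2^{-n}$ almost everywhere, so both inequalities are equalities.
\end{proof}

\begin{remark}
\begin{enumerate}
\item[(a)] The integrand in \eqref{eq:higher} is at most $1$, and it is positive only if $y_0,\dots,y_p$ lie in a common translate of $\interior K$. Thus $p+1$ independent points drawn from any distribution on $K$ lie in such a translate with probability at least $2^{-pn}$. The upper bounds for $\vol_{pn}(D_pK)$ and for its mixed volumes are attained by simplices, whereas here the extremal bodies are parallelotopes.

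\item[(b)] Let $y_1,\dots,y_m\in K$, with repetitions allowed, and assume that no translate of $\interior K$ contains $p+1$ of these points. Integrating against a fractional covering, we get $m\leq p\,N^*(K,\interior K)\leq p\,2^n$. This bound is attained by taking each vertex of a parallelotope $p$ times. For $p=1$ it is the inequality of Danzer and Gr\"unbaum.

\item[(c)] Let $A$ be a large cube. Repeating a covering of $A$ periodically shows that $N(A,\interior L)\vol_n(L)/\vol_n(A)$ is at least the translative covering density of $L$. The preprint \cite{OpenAI26} constructs bodies for which this density is at least $cn\log n$. It follows that the factor in Theorem \ref{thm:pairs} is optimal up to an absolute constant. Any argument that lowers the order of the factor in Theorem \ref{thm:main} must therefore use the relation between the covered body and the covering one. A natural first step is a quantitative form of the equality case in Theorem \ref{thm:fractional}, for bodies whose fractional covering number is within a polynomial factor of $2^n$.
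\end{enumerate}
\end{remark}

\begin{thebibliography}{99}

\bibitem{ABP25}
A.~Arman, A.~Bondarenko, and A.~Prymak.
On Hadwiger's covering problem in small dimensions.
\emph{Canad. Math. Bull.}, 2025.

\bibitem{AS15}
S.~Artstein-Avidan and B.~A. Slomka.
On weighted covering numbers and the Levi--Hadwiger conjecture.
\emph{Israel J. Math.}, 209:125--155, 2015.

\bibitem{BezdekKhan18}
K.~Bezdek and M.~A. Khan.
The geometry of homothetic covering and illumination.
In \emph{Discrete Geometry and Symmetry}, pages 1--30. Springer, 2018.

\bibitem{CHMT24}
M.~Campos, P.~van Hintum, R.~Morris, and M.~Tiba.
Towards Hadwiger's conjecture via Bourgain slicing.
\emph{Int. Math. Res. Not. IMRN}, 2024.

\bibitem{DG62}
L.~Danzer and B.~Gr\"unbaum.
\"Uber zwei Probleme bez\"uglich konvexer K\"orper von P.~Erd\H os und von V.~L.~Klee.
\emph{Math. Z.}, 79:95--99, 1962.

\bibitem{FaryRedei50}
I.~F\'ary and L.~R\'edei.
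Der zentralsymmetrische Kern und die zentralsymmetrische H\"ulle von konvexen K\"orpern.
\emph{Math. Ann.}, 122:205--220, 1950.

\bibitem{FPS26}
O.~Friedland, E.~Putterman, and M.~Szusterman.
The equality case in Godbersen's inequality and its generalizations.
arXiv:2610.04527.

\bibitem{FKMW26}
F.~Fry\v s, J.~Kotrbat\'y, M.~A. Mouamine, and S.~Wang.
Higher-order Godbersen inequality and a characterization of simplices via the face lattice.
arXiv:2610.06806.

\bibitem{Hadwiger57}
H.~Hadwiger.
Ungel\"oste Probleme Nr.~20.
\emph{Elem. Math.}, 12:121, 1957.

\bibitem{HSTV22}
H.~Huang, B.~A. Slomka, T.~Tkocz, and B.-H. Vritsiou.
Improved bounds for Hadwiger's covering problem via thin-shell estimates.
\emph{J. Eur. Math. Soc.}, 24:1431--1448, 2022.

\bibitem{KL25}
B.~Klartag and J.~Lehec.
Affirmative resolution of Bourgain's slicing problem using Guan's bound.
\emph{Geom. Funct. Anal.}, 35, 2025.

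\bibitem{K25}
J.~Kotrbat\'y.
On a generalization of Godbersen's conjecture.
arXiv:2502.02149.

\bibitem{KM26}
J.~Kotrbat\'y and M.~A. Mouamine.
Godbersen's conjecture and the $L_p$-Rogers--Shephard inequality.
arXiv:2607.20387.

\bibitem{Levi55}
F.~W. Levi.
\"Uberdeckung eines Eibereiches durch Parallelverschiebung seines offenen Kerns.
\emph{Arch. Math.}, 6:369--370, 1955.

\bibitem{Lovasz75}
L.~Lov\'asz.
On the ratio of optimal integral and fractional covers.
\emph{Discrete Math.}, 13:383--390, 1975.

\bibitem{MS65}
T.~S. Motzkin and E.~G. Straus.
Maxima for graphs and a new proof of a theorem of Tur\'an.
\emph{Canad. J. Math.}, 17:533--540, 1965.

\bibitem{Naszodi09}
M.~Nasz\'odi.
Fractional illumination of convex bodies.
\emph{Contrib. Discrete Math.}, 4(2):83--88, 2009.

\bibitem{Naszodi16}
M.~Nasz\'odi.
On some covering problems in geometry.
\emph{Proc. Amer. Math. Soc.}, 144:3555--3562, 2016.

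\bibitem{OpenAI26}
OpenAI.
Translative covering densities of order $n\log n$.
Preprint, github.com/openai/math, 2026.

\bibitem{Rogers57}
C.~A. Rogers.
A note on coverings.
\emph{Mathematika}, 4:1--6, 1957.

\bibitem{RS57}
C.~A. Rogers and G.~C. Shephard.
The difference body of a convex body.
\emph{Arch. Math.}, 8:220--233, 1957.

\bibitem{RogersZong97}
C.~A. Rogers and C.~Zong.
Covering convex bodies by translates of convex bodies.
\emph{Mathematika}, 44:215--218, 1997.

\bibitem{Schneider70}
R.~Schneider.
Eine Verallgemeinerung des Differenzenk\"orpers.
\emph{Monatsh. Math.}, 74:258--272, 1970.

\bibitem{Stein56}
S.~Stein.
The symmetry function in a convex body.
\emph{Pacific J. Math.}, 6:145--148, 1956.

\bibitem{TaoVu06}
T.~Tao and V.~H. Vu.
\emph{Additive Combinatorics}.
Cambridge University Press, 2006.

\end{thebibliography}

\end{document}
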